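# Orientational order for a Brownian liquid of identical convex objects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study translates of one convex body in $\mathbb R^d$, $d\ge2$, whose only interaction is that they cannot overlap. For a class of bodies that includes the regular $6m$-gons, $m\ge2$, and examples in every dimension, we prove that there are several Gibbs measures at every sufficiently large activity. In each ergodic Gibbs measure, the objects form a crystal with the same orientation in most of space. No lattice is imposed and no defects are excluded. As a consequence, such objects form an ordered sediment when they move as reflecting Brownian motions under weak gravity.

*AMS subject classifications:* 60K35, 82B26, 60J65, 52C17.

*Key words:* hard core objects, phase transition, Gibbs measure, packing, reflecting Brownian motion.

## 1. Introduction

Hard core objects that move as reflecting Brownian motions have a simple stationary distribution: it is uniform on the nonoverlapping configurations, up to an exponential factor due to the drift. Burdzy, Chen and Pal [BCP] used this fact to exhibit a liquid surface, a centrifuge effect and Archimedes' principle. They fixed the number of objects and let the drift tend to infinity, which forces the system into an optimal packing. The basic question that remains is whether the order of the optimal packing survives in an infinite system at finite pressure. For balls, this is the fluid/solid transition recalled in their introduction. It is open in every dimension $d\ge2$ (see [BMP]).

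We answer the question for a class of other convex bodies. The simplest is the regular polygon with $6m$ sides, $m\ge2$. As in [BCP], the objects translate but do not rotate. The polygon has $m$ densest lattice packings, which are rotations of each other. At small activity the Gibbs measure is unique, so it favors none of them. We show that at all large activities, every ergodic Gibbs measure selects one of them. Thus the rotational symmetry of the polygon is spontaneously broken, and there is a phase transition. The same holds for planar bodies with $C^1$ boundary that are arbitrarily close to the disc, and for a slightly shaved rhombic dodecahedron and its analogues in all dimensions. The precise statement is Theorem 5.1.

We do not settle the case of Euclidean balls. Our proof needs finitely many optimal orientations and flat contacts. We also make no claim about positional order or about singularities of the pressure.

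We know of no earlier proof of nonuniqueness for identical convex hard objects in the Euclidean plane or in three-dimensional space. The closest results are the following.

- Bowen, Michelen and Perkins [BMP] proved nonuniqueness for hard discs in the hyperbolic plane. Their argument relies on nonamenability.
- Bowen, Lyons, Radin and Winkler [BLRW] found a fluid/solid transition for interlocking nonconvex tiles.
- Ruelle [Ru] treated a mixture of two species, and Disertori, Giuliani and Jauslin [DGJ] treated thin plates with several allowed orientations.
- Orientational order is known for crystal models in which defects are forbidden or restricted [Ga, HMR], or are penalized increasingly with the volume [Au].

For continuum transitions driven by energy, see [LMP, HJLP, DR, OA]. For uniqueness at low activity, see [G+], and for the absence of positional order for hard discs, see [Ri].

The main difficulty is that the ground states come in continuous families. A Peierls argument removes a wall between two orientations by replacing the crystal on one side. This leaves two crystals that are out of register, and the resulting seam can cost as much as the wall did. We show that, at pressure of order $p$, a wall costs order $p$ per unit area, while a mismatch of position can be absorbed by thermal slack at cost $o(p)$. This requires knowing the free energy per object with error $o(1/p)$, in the presence of arbitrary defects. An induction on scales then replaces the cluster expansion of Pirogov–Sinai theory. Its comparison of partition functions up to surface terms is in the spirit of [Za].

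Section 2 studies a linear model of a crystal and may be read independently. Section 3 introduces the objects and describes the geometry of their packings. Section 4 contains the free energy estimates. The main results are in Section 5.

## 2. Stationary distribution for a linearized crystal

The polytope studied in this section goes back to Salsburg and Wood [SW]. We need forms of differentiability and strict concavity of its entropy. For related results on scalar fields, see [Sh].

Constants $c,C>0$ depend only on $d$ and, later, on the shape of the objects. The symbol $|\cdot|$ denotes length, area, volume or cardinality. Differential entropy is denoted by $h$. We often use the Gibbs inequality $h(u)-\mathbb EG(u)\le\log\int e^{-G}$, which is an equality when the density of $u$ is proportional to $e^{-G}$.

Let $\Lambda\subset\mathbb R^d$ be the lattice $A_d$, scaled so that its shortest vectors, the *roots*, have length 1. It is triangular for $d=2$ and face-centered cubic for $d=3$. We recall its geometry from [CS].

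- Pairs of opposite roots correspond to the edges of the complete graph on $d+1$ vertices. If $E$ contains one root from each pair and $\sigma=d/|E|$, then $\sigma\sum_{e\in E}e\otimes e=I$.
- The Voronoi region is $P=\{y:|y\cdot e|<1/2,\ e\in E\}$. Its dihedral angles are $120^\circ$. We put $v=|P|$.
- The Delaunay *cells* are hypersimplices. Their edges are the *bonds* $b=\{\xi,\xi+e\}$. The symmetries of $\Lambda$ act transitively on bonds, and those fixing a cell act transitively on its edges.
- In a basis of simple roots, all roots have coordinates in $\{0,\pm1\}$.

An *$r$-box* is a parallelepiped of $r^d$ sites in that basis. For a field $u:\Lambda\to\mathbb R^d$, put
$$\Delta_bu=e\cdot(u(\xi+e)-u(\xi)),\qquad g_b=1+\Delta_bu.$$
We call $g_b$ the *gap*, and we call $u$ *admissible* if all gaps are nonnegative. We extend $u$ affinely to the barycentric subdivision of each cell, giving the center of each face the mean of the values at its vertices.

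**Lemma 2.1.** *Let $T$ be a cell.*

(i) *There is an antisymmetric matrix $\Omega$ such that $|\nabla u-\Omega|\le C\sum_{b\subset T}|\Delta_bu|$ on $T$.*

(ii) *$\int_T\operatorname{tr}\nabla u=c_T\sum_{b\subset T}\Delta_bu$, where $c_T>0$ and $\sum_{T\supset b}c_T=\sigma v$.*

*Proof.* Suppose that $\Delta_bu=0$ on all edges of $T$. Two neighbors of a vertex are adjacent, or are opposite in a regular octahedral face, which is infinitesimally rigid. So $u$ agrees with an infinitesimal rigid motion on each vertex together with its neighbors. Two adjacent vertices and their common neighbors affinely span $\mathbb R^d$, so these motions coincide. Linear algebra gives (i).

It follows that the integral in (ii) is a linear combination of the $\Delta_bu$. Averaging over symmetries makes the coefficients equal, and the field $u(\xi)=\xi$ determines them. ∎

In particular, second differences of $u$ and jumps of $\nabla u$ are bounded by local sums of $|\Delta_bu|$.

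Let $n$ be large and even. For $t=(t_b)$, let $Z_n(t)$ be the volume of the set of fields on $\Lambda/n\Lambda$ that vanish at one pinned site and satisfy $t_b+\Delta_bu\ge0$ for all $b$. Put $s_n=n^{-d}\log Z_n(1)$. The function $Z_n$ is homogeneous of degree $d(n^d-1)$, and it is log-concave by the Brunn–Minkowski inequality. By symmetry, all partial derivatives of $\log Z_n$ at $t\equiv1$ equal $\sigma_n=\sigma(1-n^{-d})$. Hence, for all real $t_b$,
$$\log Z_n(t)\le\log Z_n(1)+\sigma_n\sum_b(t_b-1).\tag{2.1}$$

Let $W$ be uniform in the polytope with $t\equiv1$. Its law is the stationary distribution of reflected Brownian motion in that polytope. Each gap of $W$ is log-concave with mean 1. Standard moment and small ball estimates [BGVV, Chapter 2] give $\mathbb Eg_b^2\le C$ and $\mathbb P(g_b\le x)\le Cx$. Lemma 2.1 and the periodic Korn inequality $\int|\nabla u|^2\le2\int|\operatorname{sym}\nabla u|^2$ give $\mathbb E|\nabla W|^2\le C$. By log-concavity,
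$$\mathbb P(|\nabla W|>x)\le Ce^{-cx}.\tag{2.2}$$

The *cage* of a site is the set of values it can take when all other sites are fixed. It contains a ball whose radius is the smallest gap at the site. So the entropy of one site given all others is at least $-C$. Together with (2.2), this shows that $|s_n|\le C$.

For finite $U\subset\Lambda$, let $\partial U$ be the set of bonds leaving $U$.

**Lemma 2.2.** (i) *The limit $s=\lim s_n$ exists, and $s_n\ge s-Cn^{-1/3}$.*

(ii) *Put $H_U(u)=s|U|+\sigma\sum_{b\subset U}\Delta_bu$. Let $B\ge\max(2,\operatorname{diam}U)$ and $y_b\ge0$. If $u$ is a random field on $U$ with $\mathbb E|u(\xi)|^2\le B^2$ and $g_b\ge y_b$, then*
$$h(u)-\mathbb EH_U(u)\le-\sigma\sum_{b\subset U}y_b+C|\partial U|\log B.$$

*Proof.* Embed $U$ in the torus and pin a site outside $U$ and adjacent to it. Take $t_b=1-y_b$ in $U$, $t_b=1+\tau_b$ on $\partial U$, and $t_b=1$ elsewhere. By (2.1),
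$$\int Z_n(t)\prod_{b\in\partial U}\frac{e^{-\sigma_n\tau_b}\,d\tau_b}{1+\tau_b^2}\le\pi^{|\partial U|}Z_n(1)\,e^{-\sigma_n\sum y_b}.$$
On the left, integrate first over $\tau_b\ge-1-\Delta_b$. This gives at least $ce^{\sigma_n\Delta_b}/(1+\Delta_b^2)$ for each $b\in\partial U$. The sum of all $\Delta_b$ on the torus is zero. Apply the Gibbs inequality to the field equal to $u$ on $U$ and to an independent $W$ on $U^c$. Since $\mathbb E\Delta_bW=0$, we obtain
$$h(u)-\sigma_n\mathbb E\sum_{b\subset U}(\Delta_bu-y_b)\le h(W_U\mid W_{U^c})+C|\partial U|\log B.\tag{2.3}$$

Order the unpinned sites, and let $h_\xi\ge-C$ be the entropy of $W(\xi)$ given the earlier values. For each translate $U'$ of $U$ that avoids the pin, $h(W_U\mid W_{U^c})\le\sum_{\xi\in U'}h_\xi$. Averaging over translates gives, for $|U|\le n^d/2$,
$$h(W_U\mid W_{U^c})\le s_n|U|+C|U|^2/n^d.\tag{2.4}$$

Now let $U$ be an $r$-box with $r=\lfloor\sqrt n\rfloor$. Let $u$ be the uniform field of a much larger torus, minus its value at a site next to $U$. Then (2.3) and (2.4) give $h(u)\le s_nr^d+Cr^{d-1}\log r$. Revealing the larger torus box by box yields $\limsup_{n'}s_{n'}\le s_n+Cr^{-1}\log r$. This proves (i). Part (ii) follows from (2.3) and (2.4) as $n\to\infty$. ∎

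In particular, integrating over admissible fields bounded by $B$,
$$\int e^{-H_U(u)}\,du\le B^{C|\partial U|}.\tag{2.5}$$

**Lemma 2.3.** *For each $\varepsilon>0$ there is $\tau_0>0$, and then for each $\eta>0$ there is $B$, with the following property. Let $\tau\in\mathbb R^E$, $|\tau|:=\max|\tau_e|\le\tau_0$, and let $U$ be finite. The fields on $U$ that are bounded by $B$ and satisfy $g_b+\tau_e\ge0$ for $b\parallel e$ have volume at least*
$$\exp\Big[\Big(s+\sigma\sum_e\tau_e-\varepsilon|\tau|-\eta\Big)|U|-B|\partial U|\Big].$$

*Proof.* The volume $V$ of a cage is a $C^1$ function of the positive gaps at its site, and $\mathbb E\,\partial_b\log V=\sigma_n$. We first show that $\partial_b\log V$ is uniformly integrable in $n$.

The area of a section of a convex body, divided by its volume, is at most $d$ divided by the width in the normal direction. Hence
$$\partial_b\log V\le d\max_{b'\ne b}(g_b+g_{b'})^{-1},$$
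where $b'$ runs over the other bonds at the site. The same fact bounds the density of $g_b$, given all values except one endpoint of $b$, by $d$ divided by the smallest gap at that endpoint. Using the far endpoints of $b$ and $b'$ in turn, we get $h(g_b,g_{b'})\ge-C$. A log-concave density on $\mathbb R^2$ with entropy $h$ is at most $e^{2-h}$ [BM]. So $(g_b,g_{b'})$ has a bounded density, and $\partial_b\log V$ is bounded in $L^{3/2}$.

Call a *class* the set of bonds $\{\xi,\xi+e\}$ with $e\in E$ fixed and $\xi$ in a fixed coset of $2\Lambda$. The sites of a coset are independent given the others. Raise $t_b$ by $x\ge0$ on one class. By Jensen's inequality, $\log Z_n$ increases by at least $\mathbb E\log[V(g_b+x)/V(g_b)]$ per bond of the class. By uniform integrability and the tightness of the gaps in $(0,\infty)$, this is at least $\sigma_nx-o(x)$, uniformly in $n$. Concavity extends the bound to all $\tau\ge0$, and homogeneity extends it to all small $\tau$. Thus
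$$n^{-d}\log Z_n(1+\tau)\ge s_n+\sigma_n\sum_e\tau_e-\varepsilon|\tau|,\qquad|\tau|\le\tau_0.$$

Fix a large $n$. The fields counted here are bounded by $n^C$. By Fubini's theorem, we can fix the values at the sites with a coordinate divisible by $n$ so that the remaining box has configuration volume at least $Z_n(1+\tau)n^{-Cn^{d-1}}$. Repeat these values periodically. Fill the boxes contained in $U$ independently, and give the other boxes one fixed filling. Multiplying the field by $1-\eta'$ leaves slack $\eta'/2$ in each constraint. Every fixed site can then move in a ball of radius $\eta'/4$. Choosing $\eta'$ small and then $n$ large proves the lemma. ∎

A field on an $r$-box is *$\delta$-strained* if $|\sum_{b\parallel e}\Delta_bu|>\delta r^d$ for some $e\in E$.

**Lemma 2.4.** *For each $\delta>0$ there are $c_\delta,C_\delta>0$ such that, if $U$ is an $r$-box and $B\ge r\ge C_\delta\log B$, $B\geq 2$, the $\delta$-strained fields contribute at most $\exp(-c_\delta r^d)$ to the integral in (2.5).*

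*Proof.* Write $G(u)=h(u)-\mathbb EH_U(u)$ and suppose the claim fails. Then some random admissible field with $G\ge-2c_\delta r^d$ is strained in a fixed direction $e$ with a fixed sign. Lemma 2.3, with $\tau=0$, gives another field with $G\ge-2c_\delta r^d$ whose directional sums are $O(r^{d-1})$. Name the two fields $u,u'$ so that
$$\sum_{b\parallel e}(\Delta_bu-\Delta_bu')\ge\delta r^d/2.\tag{2.6}$$
The field $(u(\xi)-\xi)/2$ has half the gaps of $u$. Applying Lemma 2.2 to it gives $\mathbb E\sum_bg_b(u)\le Cr^d$.

Fix a large $k$. The sites with a coordinate divisible by $k$ cut $U$ into smaller boxes. Let $Y$ range over those at distance at least $k$ from $U^c$, and call the rest of $U$ the skeleton. Let $\omega,\omega'$ be the skeleton values of $u,u'$, and let $\Pi_Y,\Pi'_Y$ be the corresponding polytopes of admissible fillings of $Y$. Let $S_Y$ be the sum of $\Delta_bu$ over the bonds meeting $Y$, and let $d_Y$ be the contribution of these bonds to (2.6). By telescoping, both depend only on the skeleton values.

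Couple $\omega,\omega'$ by optimal transport. Then $h((\omega+\omega')/2)\ge(h(\omega)+h(\omega'))/2$ by [Mc]. Fill the midpoint skeleton uniformly and apply Lemma 2.2 to the resulting field. We get $\sum_Y\mathbb ED_Y\le3c_\delta r^d$, where
$$D_Y=\log\big|\tfrac12(\Pi_Y+\Pi'_Y)\big|-\tfrac12\log|\Pi_Y|-\tfrac12\log|\Pi_Y'|\ge0.$$
By stability of the Brunn–Minkowski inequality for convex sets [FMP], there is $\eta_k>0$ such that $D_Y\le\eta_k$ implies $|\Pi_Y\cap(\Pi'_Y-w)|\ge|\Pi_Y|/2$ for some $w$. Extend $w$ to the skeleton by $\omega'-\omega$. Fields in this intersection have $g_b\ge(\Delta_bw)^-$, and $\sum_b(\Delta_bw)^-\ge d_Y$.

By Lemma 2.1, after subtracting one infinitesimal rigid motion, the values of $\omega$ around $Y$ are bounded by $B_Y=k^C(1+\sum_{b\text{ near }Y}g_b(u))$. The constraints along lattice lines give a bound of the same form for all fields in $\Pi_Y$. We claim that
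$$\log|\Pi_Y|-s|Y|-\sigma S_Y\le-\tfrac\sigma2d_Y+Ck^d\mathbf 1_{D_Y>\eta_k}+Ck^{d-1}\log B_Y.$$
If $D_Y\le\eta_k$, apply Lemma 2.2 to the uniform law on the intersection, with $y_b=(\Delta_bw)^-$. Otherwise, apply it to the uniform law on $\Pi_Y$ with the gaps halved as above, and use $d_Y\le\sum g_b(u)$. On $\partial Y$, use $-\Delta_b=1-g_b$ directly.

By Jensen's inequality, the average of $\mathbb E\log B_Y$ is at most $C\log k$. To bound $h(\omega)$, reveal the skeleton in lexicographic order. Away from $U^c$, each value is determined by two earlier values and a second difference. Lemma 2.1 and Jensen's inequality therefore give
$$h(\omega)\le Cr^dk^{-1}\log k+Ckr^{d-1}\log B.$$
A bond inside the skeleton contributes $\sigma-\sigma g_b(u)$ to $-H_U$, and at most $g_b(u)$ to (2.6). Summing all these estimates,
$$G(u)\le r^d\Big(-\frac{\sigma\delta}4+\frac{C\log k}k+\frac{Cc_\delta k^d}{\eta_k}\Big)+Ckr^{d-1}\log B.$$
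Choosing $k$ large, then $c_\delta$ small, and then $C_\delta$ large gives a contradiction. ∎

## 3. Configuration space for identical convex objects

Let $S=-S\subset\mathbb R^d$ be open, bounded and convex, and define a norm by $S=\{\|y\|<1/2\}$. A *packing* is a set $X\subset\mathbb R^d$ such that $\|x-x'\|\ge1$ for distinct $x,x'\in X$. We call its points *particles* and put $N(A)=|X\cap A|$.

A *Gibbs measure with activity $z$* is the law of a random packing with the following property. For each bounded $A$, given $X\setminus A$, the set $X\cap A$ is a Poisson process of intensity $z$, conditioned on $X$ being a packing. For random packings, the words *stationary* and *ergodic* refer to translations of $\mathbb R^d$. Stationary Gibbs measures exist, and their ergodic components are Gibbs measures.

**Definition 3.1.** The body $S$ is *suitable* if the following hold.

(a) $S$ contains the open ball of radius $1/2$ about $0$. The set $\mathcal N$ of unit vectors $n$ with $n/2\in\partial S$ is finite, and near each such point, $S$ coincides with $\{y\cdot n<1/2\}$.

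(b) There are $m\ge2$ orthogonal images $\Lambda_1,\dots,\Lambda_m$ of $\Lambda$ whose roots all lie in $\mathcal N$. The orthogonal symmetries of $S$ permute them transitively.

(c) $\|\xi\|>1$ for each nonzero $\xi\in\Lambda_i$ that is not a root.

(d) If $d\ge3$, then $|S|\ge v-\theta_d$. The constant $\theta_d>0$ is chosen in Lemma 3.3.

Note that $n\cdot y\le\|y\|\le|y|$ for $n\in\mathcal N$.

**Example 3.2.** (i) The regular $6m$-gon with inradius $1/2$ is suitable for each $m\ge2$. If $S_0$ is this polygon, then $(1-\eta)S_0+\eta B(0,1/2)$ is also suitable, for $0<\eta<1$.

(ii) Let $d\ge3$. Let $g$ be a reflection close to a mirror symmetry of $\Lambda$, with $g\Lambda\ne\Lambda$. For small $\eta>0$, the body $S=(1-\eta)(P\cap gP)+\eta B(0,1/2)$ is suitable.

Indeed, (a) and (d) are clear, and $\mathcal N$ consists of the roots of $\Lambda$ and $g\Lambda$. For (b), color each root of $\Lambda_i$ by one of these two lattices that contains it. In a two-coloring of a complete graph, one color forms a connected spanning subgraph. The roots of that color generate $\Lambda_i$, so $\Lambda_i$ is $\Lambda$ or $g\Lambda$. For (c), $\partial S$ is $C^1$, so it can meet $\partial P$ only in the relative interiors of facets. If $\xi/2$ lies in such an interior, then $\xi$ is a root.

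From now on, $S$ is suitable. We say that $X$ is *$\delta$-close* to a set $\Lambda'$ on a closed ball if each point of either set in that ball is at distance less than $\delta$ from the other set.

Let $\rho$ be the circumradius of $P$ plus 1, and put $R=100\rho$. Choose $\delta_1$ small depending on $d$, and $\delta_0\le\delta_1$ small depending on $S$. A particle $x$ is *tame* if $X-x$ is $\delta_1$-close to an orthogonal image of $\Lambda$ on $B(0,R)$. It is *ordered of type $i$* if $X-x$ is $\delta_0$-close to $\Lambda_i$ there. Ordered particles within distance $10\rho$ have the same type.

Near a tame particle, particles correspond to lattice sites. Interpolating their positions as in Section 2 gives a map $y(\zeta)$ whose gradient is close to an orthogonal matrix. The images of cells tile a neighborhood, consistently for nearby tame particles. Share each deformed cell equally among its vertices, and let $J(x)$ be the volume received by $x$.

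All edges have length at least 1. By Lemma 2.1 and Taylor's formula, a deformed cell differs from a congruent copy of $T$ by at most $C\sum(\text{edge length}-1)$. For the same reasons,
$$J(x)-v\ge c\sum(\text{edge length}-1),\tag{3.1}$$
where the sum is over the edges of the cells at $x$.

**Lemma 3.3.** *The volume of the $\rho$-neighborhood of a packing can be shared among its particles, by a bounded translation invariant rule of finite range $R_1$, so that the share $V(x)$ of $x$ has the following properties.*

(i) *$V(x)\ge v$.*

(ii) *Each particle that is not ordered is within $R_1$ of a particle with $V\ge v+c$.*

(iii) *$V(x)=J(x)$ if all particles within $R_1$ of $x$ are ordered.*

Here sharing means a partition of the neighborhood, followed by transfers between particles at bounded distance.

*Proof.* If $d=2$, assign to $x$ its Voronoi region intersected with $B(x,\rho)$. If $d\ge3$, assign to it $S+x$, together with the part of that truncated region which lies in no object. Let $f_0(x,\cdot)$ be the indicator of the assigned set and $V_0(x)$ its volume.

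We claim that $V_0\ge v-\theta_d$, and that each particle that is not tame lies within distance $R'$ of a *rich* particle, meaning one with $V_0\ge v+c_1$. Here $c_1$ and $R'\ge2R$ depend only on $d$, provided that $\theta_d$ is small.

For $d=2$, every Voronoi region in a packing of discs of diameter 1 has area at least $v$, with equality only for the regular hexagon [FT]. Saturating the packing shows that the same holds after truncation. The claim follows by compactness.

For $d\ge3$, we have $V_0\ge|S|$. If the second assertion failed, a limit with $\theta_d,c_1\to0$ and $R'\to\infty$ would give a packing by translates of $P$ that covers its own $\rho$-neighborhood. This would be a tiling whose centers are not a translate of $\Lambda$. But at a generic point of a $(d-2)$-face of a tile, all dihedral angles are $120^\circ$ or $180^\circ$, and one is $120^\circ$. So all are $120^\circ$. Overlapping facets therefore coincide, and the centers do form a translate of $\Lambda$. This proves the claim.

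We now pass gradually from $V_0$ to $J$. Let $f_1(x,\cdot)$ be the density of the sharing that defines $J(x)$, and put
$$T(x,x')=\int\big[f_1(x,\cdot)f_0(x',\cdot)-f_1(x',\cdot)f_0(x,\cdot)\big].$$
Suppose that all particles within $R$ of $x$ are tame. Then $\sum_{x'}T(x,x')=J(x)-V_0(x)$. The function $T$ is Lipschitz in the positions, with a constant depending only on $d$. It vanishes on any lattice, because a point reflection exchanges $x$ and $x'$. By (3.1),
$$|T(x,x')|\le C\sum_{|x''-x|\le R}(J(x'')-v).$$

Let $d_x$ be the distance from $x$ to the particles that are not tame, and fix a large $k$. Put $\chi(x)=0$ if $d_x\le R'$, and $\chi(x)=\min(1,e^{(d_x-k^2)/k})$ otherwise. Define
$$V_1(x)=V_0(x)+\sum_{x'}\min(\chi(x),\chi(x'))\,T(x,x').$$
Then $V_1(x)=J(x)$ if $d_x>k^2+R$. In general,
$$V_1(x)-v\ge(1-\chi(x))(V_0(x)-v)+\chi(x)(J(x)-v)-\frac Ck\sum_{|x'-x|\le R}\chi(x')(J(x')-v)-Ce^{-k}.$$

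Let each $x$ with $d_x\le k^2+R$ receive from each $x'$ the corresponding term of the last sum. Let it also receive $\theta_d+Ce^{-k}$ from every rich particle with $\chi=0$ within distance $2k^2$. For large $k$, the first kind of payment costs $x'$ at most $\chi(x')(J(x')-v)$. The second kind costs a rich particle at most $Ck^{2d}(\theta_d+e^{-k})$. Choose $k$, and then $\theta_d$, so that this is at most $c_1/2$. The resulting shares satisfy (i) and (iii).

Property (ii) is now clear if $d_x\le3k^2$. Otherwise $V=J$ near $x$. If $J-v$ is small throughout $B(x,2R)$, then (3.1) shows that $X$ is very close to a congruent copy of $\Lambda$ on $B(x,R)$. The bonds have length close to 1 and norm at least 1, so they are close to $\mathcal N$. Hence $x$ is ordered. ∎

Define the *excess* of a set $A$ by
$$\mathcal E(A)=\sum_{x\in X\cap A}(V(x)-v)+|\{y\in A:\operatorname{dist}(y,X)\ge\rho\}|\ge0.$$
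For a cube $Q$, we have $\mathcal E(Q)=|Q|-vN(Q)+O(|\partial Q|)$.

Let $p$ be a large parameter. The symbol $o(\cdot)$ will refer to $p\to\infty$. With $\alpha=1/(4d^2)$, put
$$a=\frac1{p-1},\quad\gamma=\frac{\log^2p}p,\quad\ell_0=p^{1-(d+2)\alpha},\quad\ell_1=p^{1-\alpha},\quad L=\lceil p^{1+\alpha}\rceil.$$
Let $\Lambda_i^*=(1+a)\Lambda_i$ and $v^*=(1+a)^dv$.

Let $\mathcal G_i$ be the $\rho$-neighborhood of the ordered particles of type $i$, and put $\mathcal G=\bigcup_i\mathcal G_i$. The sets $\mathcal G_i$ are at distance at least 1 from each other. By the relative isoperimetric inequality, each cube $Q$ has a type $i$ such that
$$|Q\cap\mathcal G\setminus\mathcal G_i|\le C|Q\setminus\mathcal G|^{d/(d-1)}.\tag{3.2}$$

On $\mathcal G_i$, write the interpolation as $y(\zeta)=(1+a)\zeta+au(\zeta)$. For neighboring particles, $ag_b=e\cdot(x'-x)-1$. So $u$ is admissible, by Definition 3.1(a). The *displacement* $\varphi(y(\zeta))=au(\zeta)$ is well defined modulo $\Lambda_i^*$. Lemmas 2.1 and 3.3, together with (3.1), give
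$$\begin{aligned}|\nabla\varphi|^2+|\operatorname{sym}\nabla\varphi|&\le C\big(a+\mathcal E(B(y,C))\big)&&\text{on }\mathcal G,\\ \mathcal E(B(y,C))&\ge c&&\text{if }\operatorname{dist}(y,\mathcal G^c)\le1.\end{aligned}\tag{3.3}$$

Put $\Phi(y)=\Lambda_i^*+\varphi(y)$. Let $\varrho$ be the distance between translates of the same lattice, truncated at 1. Set $\varrho=1$ if the types differ or an argument is undefined. With $w=|\nabla\varphi|\mathbf 1_{\mathcal G}+\mathbf 1_{\operatorname{dist}(\cdot,\mathcal G^c)\le1}$, we have, for almost all pairs,
$$\varrho(\Phi(y),\Phi(y'))\le w(y)+\int_{[y,y']}w.\tag{3.4}$$

Fix a constant $R_2$ that is much larger than the ranges above. Let $A^\circ$ consist of the points at distance at least $R_2$ from $A^c$. Let $D_1(A)$ be $\mathcal E(A)$ with the terms $V(x)-v\le\gamma$ omitted, and put $D(A)=D_1(A)+\int_{A^\circ}w^2$.

The next lemma excludes large dislocations when $D$ is small. Its slicing argument is a version, for maps into a torus, of one used for Korn–Poincaré inequalities [CCF].

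**Lemma 3.4.** *Let $Q$ be a cube of side $L$ with $D=D(Q)\le L^d/\ell_1^2$. There are a type $i$ and a $(1/\ell_0)$-Lipschitz map $\psi:\mathbb R^d\to\mathbb R^d$ such that*
$$O=\{y\in Q:\varrho(\Phi(y),\Lambda_i^*+\psi(y))>1/10\}$$
*has volume at most $C(\ell_0^2D+\ell_0L^{d-1})$.*

*Proof.* The choice of $\alpha$ gives $D=o(\ell_0^{d-1})$. By (3.2), $|Q^\circ\setminus\mathcal G_i|=o(\ell_0^d)$ for some $i$. We work at distance at least $C\ell_0$ from $\partial Q$. Define $w_1$ as $w$, with $\operatorname{sym}\nabla\varphi$ in place of $\nabla\varphi$.

For $k$ in the dual lattice of $\Lambda_i^*$, put $\varphi_k=k\cdot\varphi\in\mathbb R/\mathbb Z$. Along a segment in $\mathcal G_i$ parallel to $k$, this function changes by at most $|k|\int w_1$. Write $\approx$ for equality up to boundedly many such integrals, and $\partial_h$ for the difference with step $h$. Since $\varphi_k=\varphi_{k+l}-\varphi_l$,
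$$\partial_{\tau l}\partial_{\tau l}\varphi_k\approx\partial_{\tau l}\partial_{\tau(k+l)}\varphi_k\approx0.$$
Let $f,f'$ belong to a basis of the dual lattice. Subtract the second differences with steps $\tau(f\pm f')/2$ about a common center. This gives $\partial_{\tau f}\partial_{\tau f'}\varphi\approx0$.

For $\tau\in[\ell_0,C\ell_0]$, let $q(y)=\varrho(\Phi(y),\Phi(y+\tau f))$ on $\mathcal G_i$, and $q=1$ elsewhere. Then $|q(y+\tau f')-q(y)|$ is at most $C\int w_1$ over the translate by $y$ of a fixed connected union of segments, each of length of order $\ell_0$. This also holds if one of the segments leaves $\mathcal G$, since the integral is then at least 1.

Average over a fundamental parallelepiped of $\tau$ times the dual lattice, and sum along a chain of its translates of length $C\ell_1$. By (3.3), the means of $q$ at the two ends differ by at most
$$C(\gamma\ell_1+\ell_0^{1-d}D)=o(1).$$
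By (3.4), the mean of $q$ over a cube of side $\ell_1$ is at most $C\ell_0(D/\ell_1^d)^{1/2}+o(1)=o(1)$. So the mean of $q$ is $o(1)$ over every such parallelepiped.

Each vector of length at most $4d\ell_0$ is a sum of $2d$ vectors $\pm\tau f$. Hence, for every cube $K$ of side $4\ell_0$, the integral $\iint_{K\times K}\varrho(\Phi(y),\Phi(y'))^2$ is $o(\ell_0^{2d})$. By (3.4), it is also at most $C\ell_0^{d+2}\int_Kw^2$. So there is a translate $\Phi_K$ of $\Lambda_i^*$ such that
$$\int_K\varrho(\Phi,\Phi_K)^2\le\min\Big(o(\ell_0^d),\ C\ell_0^2\int_Kw^2\Big).$$
Take the cubes centered on $\ell_0\mathbb Z^d$. Neighboring values $\Phi_K$ are at distance $o(1)$, so they lift consistently to $\mathbb R^d$. Interpolate and extend the lifts to obtain $\psi$. Chebyshev's inequality bounds $|O|$. ∎

Let $A\subset B(0,dL)$ be a union of unit grid cubes. A particle $x$ is *calm* if $B(x,R_2)$ lies in $A^\circ$ and contains no particle with $V>v+\gamma$. Calm particles are ordered and have $V=J$.

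A *labeling* consists of sets $U_i\subset\Lambda_i\cap B(0,CL)$ and injections of $U_i$ into the particles of type $i$. We require that bonds go to neighboring particles in the corresponding direction, and that all particles within $2\rho$ of a labeled one are calm. The *cost* $n$ of the labeling is $\sum_i|\partial U_i|$ plus the number of unlabeled particles in $A$.

**Lemma 3.5.** *Every packing has a labeling with*
$$n\le C\big(|\partial A|+D_1(A)/\gamma+\ell_1D(A)+|A|/\ell_1\big).$$
*If $A$ is a cube of side $L$, the last term may be omitted.*

*Proof.* If Lemma 3.4 applies, take $\psi$ and $O$ from it, with $|\psi(0)|\le C$. Otherwise take $\psi=0$ and $O=A$.

We round at random, as in the lifting of maps of bounded variation [DI]. Let $\beta$ be uniform in $B(0,1/10)$. Give a calm particle $x$ of type $j$ the point of $\Lambda_j$ nearest to $(x-\psi(x)-\beta)/(1+a)$. Call a pair of calm neighbors *torn* if their labels do not differ by the correct root.

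A pair at $x$ is torn with probability at most $C(\int_{B(x,2\rho)}w+\operatorname{Lip}\psi)$. It cannot be torn unless $B(x,1/2)\subset O$, because $\varphi$ and $\psi$ vary by $o(1)$ near $x$. So, for some $\beta$, the number of torn pairs is at most
$$C(D|O|)^{1/2}+C|O|\operatorname{Lip}\psi.$$
This is at most $C(\ell_0D+L^{d-1})$ in the first case, and at most $C(\ell_1D+|A|/\ell_1)$ in the second. For a cube of side $L$ in the second case, $|A|/\ell_1\le\ell_1D$.

Remove all labels within a large constant distance of a torn pair or of a particle that is not calm. Two remaining particles with equal or adjacent labels are at bounded distance, so they are joined by a short path with no torn pair. Hence they are equal or are the correct neighbors. At most $C(|\partial A|+D_1/\gamma)$ particles of $A$ are not calm, and the bound on $n$ follows. ∎

## 4. Free energy of random packings

We parametrize all large activities by
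$$\log z=p-s-d\log a.$$
Let $\Psi=\lim|Q|^{-1}\log\Xi(Q)$ be the pressure, where $\Xi(Q)$ is the grand canonical partition function of the cube $Q$. Put $\Psi_0=p/v^*$ and
$$\mathcal H(A)=\Psi_0\mathcal E(A)+(\Psi_0v-\log z)N(A)+(\Psi-\Psi_0)|A|.$$
For cubes, $\mathcal H(Q)=\Psi|Q|-N(Q)\log z+O(p|\partial Q|)$. For any random packing $X$, define
$$F(X,A)=h(X\cap A)-\mathbb E\mathcal H(A),$$
where the entropy is taken with respect to $\sum_n(n!)^{-1}dx_1\cdots dx_n$. We use three standard consequences of the Gibbs inequality and the chain rule (see [GZ] for specific entropy).

**(F1)** $F(X,\cdot)$ is subadditive over disjoint sets.

**(F2)** If $I$ is a discrete random variable with Shannon entropy $H(I)$, then
$$F(X,A)\le\sum_j\mathbb P(I=j)F(X\mid I=j,\,A)+H(I).$$

**(F3)** If the law of $X$ is periodic, then $f(X)=\lim F(X,Q)/|Q|\le0$. This number is invariant under the symmetries of $S$ and does not decrease under a random translation. If $X$ is stationary, then $F(X,A)\ge f(X)|A|$ for every translated union $A$ of unit grid cubes. Stationary Gibbs measures have $f=0$.

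For the last assertion, note that the density of a Gibbs measure in $Q$ is at most $z^{N(Q)}/\Xi(Q^\circ)$.

**Lemma 4.1.** $\Psi\ge\Psi_0-Cp^{-2}$.

*Proof.* Take $W$ on $\Lambda_1/n\Lambda_1$, with $n$ of order $p^6$. By (2.2), with probability at least $1/2$ we have $|\nabla W|\le\sqrt p$ everywhere. On this event, the points $(1+a)\xi+aW(\xi)+x_0$ form a packing of a torus of volume $v^*n^d$, by Definition 3.1(a) and (c). Each packing arises from at most $n^d$ pairs $(W,x_0)$. So the partition function of the torus is at least $c\exp(n^d(p+s_n-s))$.

It is also at most $\exp(\Psi v^*n^d+Cpn^{d-1})$, as we see by deleting a boundary layer and placing independent copies side by side. Now use Lemma 2.2(i). ∎

Given $\eta>0$ and $\lambda\ge1$, call a point $y\in\mathcal G_i$ *$i$-flat* if

- $X$ is $\eta$-close to $\Phi(y)$ on $B(y,R_2)$, and
- the mean of $\varrho(\Phi(y),\Phi(\cdot))^2$ over $B(y,2d\lambda)$ is at most $\eta^2$.

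Let $\mathcal F_i$ be the set of these points, and put $\mathcal F=\bigcup_i\mathcal F_i$. Two $i$-flat points within distance $d\lambda$ satisfy $\varrho(\Phi(y),\Phi(y'))\le C\eta$.

**Proposition 4.2.** *The following bounds hold uniformly over random packings $X$.*

(i) *If $A$ is a union of unit grid cubes with diameter at most $dL$, then*
$$F(X,A)+(\Psi-\Psi_0)|A|\le C|A|\ell_1^{-1}\log p+C|\partial A|\log^2p.$$

(ii) *Fix $\eta$ and $M$, and let $\lambda\le Mp$. Let $A$ be a finite union of cubes from a grid of integer mesh at least $L$. Let $A^-$ be the set of points at distance at least $dL$ from $A^c$. Then*
$$F(X,A)+cp\,\mathbb E|A^-\setminus\mathcal G|+\frac{c'}p\,\mathbb E|A^-\setminus\mathcal F|\le o(1/p)|A|+o(p)|\partial A|,$$
*where $c'>0$ may depend on $\eta$ and $M$, but $c$ does not.*

*Proof.* We first consider $A$ as in (i), translated to the origin. Fix $\delta>0$ and put $r=\lceil\log^7p\rceil$. Use the labeling of Lemma 3.5. The labeled positions define admissible fields $u_i$ on $U_i$, bounded by $p^3$.

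*Step 1: expansion of the volume.* Since $\Psi_0v^*-\log z=s+d\log a$,
$$\mathcal H(A)-(\Psi-\Psi_0)|A|\ge(s+d\log a)N(A)+\Psi_0D_1(A)+\Psi_0\sum_{x\text{ calm}}(J(x)-v^*)-Cn.$$
Let $\chi_0$ equal, on each deformed cell, the fraction of its vertices that are calm, and let it vanish elsewhere. Where $\chi_0>0$, we have $|\nabla\varphi|\le C\sqrt\gamma$ and $|\operatorname{sym}\nabla\varphi|\le C\gamma$. Put
$$\mathsf M(B)=\tfrac12\big((\operatorname{tr}B)^2-\operatorname{tr}(B^2)\big)\ge\tfrac12|B|^2-|\operatorname{sym}B|^2.$$
We have $\nabla y=(1+a)(I+\nabla u/p)$ and $\nabla\varphi=I-(I+\nabla u/p)^{-1}$. Expanding the determinant and using Lemma 2.1(ii),
$$\Psi_0\big(|y(T)|-(1+a)^d|T|\big)=\frac{c_T}v\sum_{b\subset T}\Delta_bu+\Psi_0\int_{y(T)}\big[\mathsf M(\nabla\varphi)+O(\sqrt\gamma\,|\nabla\varphi|^2)\big].$$
Sum this over cells with weights $\chi_0$. Since $\Delta_bu\ge-1$, the linear terms contribute at least $\sigma\sum_i\sum_{b\subset U_i}\Delta_bu_i-Cn$.

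*Step 2: the quadratic term.* Let $\varphi_r(y)$ be the mean of a local lift of $\varphi$ over the parallelepiped centered at $y$ that has the shape of an $r$-box of $\Lambda_i^*$. Let $\chi$ be a 1-Lipschitz cutoff that vanishes within $Cr$ of $\{\chi_0<1\}$ and equals 1 beyond distance $Cr+1$. Put $\tilde\varphi=\varphi+\chi(\varphi_r-\varphi)$.

By Lemma 2.1, $\nabla\varphi$ oscillates by at most $Cr\gamma$ on each parallelepiped used. So $\tilde\varphi-\varphi$ and its gradient are $O(r^2\gamma)$. Their support is a compact subset of the interior of $\{\chi_0=1\}$. Integration by parts gives
$$\int\chi_0\mathsf M(\nabla\varphi)=\int\chi_0\mathsf M(\nabla\tilde\varphi).$$

Consider a point at distance at least $Cr$ from all unlabeled particles, with $\chi_0>0$, and the nearest $r$-box of labels. By Lemma 2.1, $\int_T\operatorname{sym}\nabla u$ is a linear function of the $\Delta_bu$, with translation invariant coefficients. If the box is not $\delta$-strained, it follows that
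$$|\operatorname{sym}\nabla\tilde\varphi|\le C\big(\delta/p+\gamma/r+\gamma^{3/2}+|\nabla\tilde\varphi|^2+r^2\gamma^2\big).$$
If it is strained, we use the bound $C\gamma$. The remaining points with $\chi_0>0$ have volume at most $Cr^dn$, and there we use the bound $Cr^2\gamma$.

Define $\tilde w$ and $\tilde D$ as $w$ and $D(A)$, with $\tilde\varphi$ in place of $\varphi$. By (3.3), the part of $A^\circ$ where $\chi_0<1$ contributes at most $C(D_1+\gamma|\partial A|)$ to $\tilde D$. Let $N_\delta(u_i)$ count the $\delta$-strained $r$-boxes in $U_i$, and put $\kappa=p^{-1}\log^5p$. We have shown that $\mathcal H(A)-(\Psi-\Psi_0)|A|$ is at least
$$\sum_i\big[H_{U_i}(u_i)+d|U_i|\log a-\kappa N_\delta(u_i)\big]-Cn\log p+cp\tilde D-\mathrm{Err},\tag{4.1}$$
where $\mathrm{Err}=C|\partial A|\log^2p+(C\delta^2+o(1))|A|/p$.

We have $D\le2\tilde D+Cr^4\gamma^2|A|$, while $\gamma^{-1}\log p$ and $\ell_1\log p$ are $o(p)$. By Lemma 3.5, we may therefore replace $-Cn\log p$ in (4.1) by $+C_1n\log p$, for any fixed $C_1$. This halves $c$ and adds $C|A|\ell_1^{-1}\log p$ to an error of the same form. The added term is absent for cubes of side $L$.

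*Step 3: summing over labelings.* Cut $U$ by a grid of $r$-boxes. Each cut bond has weight $e^{-\sigma\Delta_b}\le e^\sigma$. Apply (2.5) and Lemma 2.4 to the complete boxes, and (2.5) to the remainder. Hölder's inequality over the $r^d$ positions of the grid gives
$$\int e^{-H_U+c_\delta N_\delta}\le p^{C(|\partial U|+|U|/r)}.$$
Interpolating with (2.5), again by Hölder's inequality,
$$\int e^{-H_U+\kappa N_\delta}\le p^{C|\partial U|}\exp\Big(\frac{C\kappa|U|\log p}{c_\delta r}\Big)=p^{C|\partial U|}e^{o(|U|/p)}.$$

A finite set is determined by its boundary. So the choices of the sets $U_i$ and of the unlabeled positions contribute at most $p^{Cn}$ for cost $n$. The Jacobians $a^{d|U_i|}$ cancel the terms $d|U_i|\log a$. For large $C_1$, the sum over $n$ is bounded. The Gibbs inequality now yields (i). Since $\delta$ is arbitrary, it also yields, for cubes $Q$ of side $L$,
$$F(X,Q)+cp\,\mathbb E\tilde D\le o(L^d/p).\tag{4.2}$$
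Here we used Lemma 4.1.

*Step 4: flatness.* Clearly $|Q^\circ\setminus\mathcal G|\le\tilde D$. Inequality (3.4) holds with $\tilde w$ in place of $w$, up to an error $Cr^2\gamma$. The first condition for flatness fails on a volume of at most $C(L^{d-1}+D_1/\gamma)$. The Cauchy–Schwarz and Markov inequalities therefore give
$$|Q\setminus\mathcal F|\le C(\lambda^2\eta^{-2}+\gamma^{-1})\tilde D+o(L^d).$$

To prove (ii), cut $A$ by a grid of mesh $L$ with a random integer offset, and use (F1). Apply (4.2) to the complete cubes and (i) to the others. The latter contribute at most $C|\partial A|(L/\ell_1)\log p=o(p)|\partial A|$. Each point of $A^-$ lies in $Q^\circ$, for a complete cube $Q$, with probability at least $1/2$. ∎

Applying (i) to a stationary Gibbs measure shows that $\Psi-\Psi_0=o(1)$.

We now show that crystals of the same type can be joined cheaply. Let $t=\lceil M_1p\rceil$ and $\lambda=M_2t$, where $M_2$ is an integer. If $A$ is a union of cubes of the grid of mesh $\lambda$, let $\partial'A$ be obtained by moving each face of $\partial A$ a distance $t$ into $A$.

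**Proposition 4.3.** *There is $K$, depending only on $S$, with the following property. For each $\varepsilon>0$, one can choose $\eta,M_1,M_2$ so that the following holds for large $p$. Let a cube $Q$ be partitioned into unions $A_j$ of cubes of mesh $\lambda$. Let $X^j$ be random packings and let $i$ be a type. Then there is a stationary packing $Y$ with*
$$|Q|f(Y)\ge\sum_j\Big[F(X^j,A_j)-\varepsilon p|\partial A_j|-Kp\,\mathbb E|\partial'A_j\setminus\mathcal F_i(X^j)|\Big].$$
*If $Q$ is the only piece, then also*
$$|Q|\,\mathbb P(0\notin\mathcal F_i(Y))\le\mathbb E|Q\setminus\mathcal F_i(X^1)|+C\lambda|\partial Q|.$$

*Proof.* Repeat the partition periodically, with independent packings in all pieces. We modify the packing $X$ in each piece $A$ near $\partial A$, and finally translate everything at random. The second assertion will be clear from the construction.

*Removing a layer.* Consider the cubes of mesh $t$ in $A$ that touch $\partial A$. Over each face of $\partial A$, take the slab of thickness $t$, leaving a margin $2t$ along its sides. The other cubes of the layer, and the sides of the slabs, have total surface area at most $C|\partial A|/M_2$.

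Let $C_0$ be a large constant. Increase the thickness of each slab to a number $t'\in[t,t+1]$ such that the expected number of particles within $C_0\eta$ of its inner face is at most $C\eta\lambda^{d-1}$. Call an $i$-flat point of the corresponding face of $\partial'A$ *usable* if no such particle is within $R_2$ of it.

Delete all particles in the slabs and in the other cubes of the layer. By Proposition 4.2(i), this region has $F\le o(p)|\partial A|$. The added slivers contribute only $C\log p$ per unit area. So, by (F1), the remaining region has free energy at least $F(X,A)-o(p)|\partial A|$.

*Filling a slab.* Let $\nu$ be the inward normal, and let the subscript 1 denote depth in the direction $\nu$. Attach to the outer face, periodically, a translate $\Lambda'$ of $\Lambda_i^*$ with no point at depth zero. The slab on the other side of the face uses the same $\Lambda'$. Choose $b$, depending on $X$, with $|b|\le C$, such that $X$ is $C_0\eta$-close to $\Lambda'+b$ on the ball of radius $R_2/2$ about every usable point.

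Take the points $\zeta\in\Lambda'$ with $0<\zeta_1<t'-b_1$, and apply the affine map
$$\zeta\mapsto\zeta+C_1\eta\nu+(b-2C_1\eta\nu)\frac{\zeta_1}{t'-b_1},$$
where $C_1$ is large compared with $C_0$. Keep the images that lie in the slab, at distance at least $3\rho$ from its sides. Within $3\rho$ of the inner face, keep only those that are within $R_2/4$ of a usable point. Let $U$ be the corresponding set of sites.

The linear part of the map is $I+G$, where $G$ has rank at most one and $|G|\le C/t$. Put $\tau_e=p\,e\cdot Ge$, so that $|\tau|\le C/M_1$. Displace the retained points by $au$, where $u$ is uniform in the set of Lemma 2.3, with small parameters $\varepsilon',\eta'$. Fill the other cubes of the layer in the same way, with $G=0$, staying $3\rho$ away from their boundaries.

*The result is a packing.* Neighbors inside a slab satisfy $e\cdot(x'-x)=1+a(g_b+\tau_e)\ge1$. A bond across the outer face, or across the usable part of the inner face, has $e\cdot\nu\ne0$ and hence $|e\cdot\nu|\ge c$. The offsets increase $e\cdot(x'-x)$ by at least $cC_1\eta$. This exceeds the errors, which are at most $C_0\eta+o(1)$. Other nearby pairs satisfy the constraint by Definition 3.1(c), if $\eta$ is small.

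*Its free energy.* Entropies add by the chain rule. In the bulk of a slab, $V=J$. The sum of these volumes is $v^*\det(I+G)$ per particle, up to a total error $o(1)\lambda^{d-1}$, because the terms linear in $u$ telescope. Now $\det(I+G)=1+\operatorname{tr}G$ and $\sigma\sum_e\tau_e=p\operatorname{tr}G$. So the bulk free energy per particle is at least
$$s+\sigma\sum_e\tau_e-\varepsilon'|\tau|-\eta'+d\log a+\log z-p\det(I+G)-o(1)=-\varepsilon'|\tau|-\eta'-o(1).$$

It remains to count the excess within bounded distance of the seams. It is at most $C$ per unit area everywhere. It is at most $C\eta$ per unit area along the outer faces and near usable points, away from the margins, since the packing there is $C\eta$-close to a lattice. All other boundary terms are $O(\log p)$ per unit area. The total loss is therefore at most
$$Cp\big(\varepsilon'+M_1\eta'+\eta+M_2^{-1}+o(1)\big)|\partial A|+Cp\,\mathbb E|\partial'A\setminus\mathcal F_i|.$$
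Choose $\varepsilon'$, $\eta$ and $1/M_2$ small. Then choose $M_1$ so that $|\tau|\le\tau_0$, and finally choose $\eta'$ small. ∎

## 5. Macroscopic effects

### 5.1. Spontaneous choice of an orientation

Say that a packing is *$(i,\delta)$-crystalline at $y$* if it is $\delta$-close to a translate of $\Lambda_i$ on $B(y,1/\delta)$.

**Theorem 5.1.** *Let $d\ge2$ and let $S$ be suitable. For each $\delta>0$, there is $z_0<\infty$ such that the following holds for all $z\ge z_0$. For every ergodic Gibbs measure $\mu$ with activity $z$, there is $i\in\{1,\dots,m\}$ such that*
$$\mu\big(X\text{ is }(i,\delta)\text{-crystalline at }0\big)>1-\delta.$$
*Every $i$ occurs. In particular, there are at least $m$ mutually singular Gibbs measures at every sufficiently large activity.*

Thus one orientation occupies almost all of space, although the activity is finite and defects occur with positive density. For the regular $6m$-gon, no ergodic Gibbs measure is invariant under the rotation by $\pi/(3m)$, which preserves the polygon.

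*Proof.* We choose constants in the following order: $\beta$ small, $q$ small, $\varepsilon$ small, $\eta,M_1,M_2$ as in Proposition 4.3, and $k_0$ large. Then we take $p$ large. Let $L_*$ be the smallest multiple of $\lambda$ exceeding $p^2/(c'\beta)$, with $c'$ from Proposition 4.2.

Let $\mu$ be any stationary Gibbs measure. By (F3) and Proposition 4.2(ii),
$$\mu(0\notin\mathcal G)=o(p^{-2}),\qquad\mu(0\notin\mathcal F)=o(1).\tag{5.1}$$

*Step 1: blocks and contours.* For $l\in\mathbb Z^d$, let $K_l=L_*(l+[0,1)^d)$, and let $K_l^+$ be the concentric cube of side $5L_*$. The block $l$ is *bad* if
$$|K_l^+\setminus\mathcal G|>\beta L_*^{d-1}\quad\text{or}\quad|K_l^+\setminus\mathcal F|>\beta^2L_*^d.$$
Otherwise it is *good*. By (3.2), a good block has a type $i$ such that
$$L_*^{-d}|K_l^+\setminus\mathcal F_i|\le C\beta^{d/(d-1)}.\tag{5.2}$$
Good blocks that touch have the same type. By (5.1) and (3.2), a block is bad with $\mu$-probability $o(1)$, and the left side of (5.2) has expectation $o(1)$ on the event that the block is good.

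Distances between blocks are measured in the maximum norm. A *contour* is a component of the set of blocks within distance 4 of a bad block, with diagonal adjacency allowed. The *hull* of a finite contour consists of the contour and the blocks it encloses. Hulls are nested or disjoint. The exterior boundary of a finite contour is connected [Ti], so its blocks are good and have a common type.

For $h\ge1$, let $\Gamma_h$ be the union of the contours of diameter at least $h$. We color each block outside $\Gamma_h$ as follows. If it lies in the hull of a smaller contour, it takes the exterior type of the outermost such contour. Otherwise it takes its own type. Adjacent blocks outside $\Gamma_h$ have the same color. A block adjacent to $\Gamma_h$ lies in no smaller hull, so it is good and its color is its type. Put
$$d_l=\begin{cases}1,&l\in\Gamma_h,\\ L_*^{-d}|K_l^+\setminus\mathcal F_{\text{color}(l)}|,&l\notin\Gamma_h.\end{cases}$$

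*Step 2: the induction hypothesis.* Let $\ell=kL_*$ and $Q=[0,\ell)^d$. We will prove the following for $k=k_0,2k_0,4k_0,\dots$.

> $(\mathrm P_k)$ For some $i$, there is a stationary packing $Y$ with $f(Y)-(p/\ell)\,\mathbb P(0\notin\mathcal F_i(Y))\ge-qp/\ell$.

By Definition 3.1(b), the statement then holds for every $i$. Write $\bar F(X)$ for the mean of $F(X,Q+y)$ over $y\in Q$.

Here is a sufficient condition. Let $X$ have law $\mu$, and let $I\in\{0,\dots,m\}$ be a function of $X$ such that $\mu(I=0)\le1/2$ and
$$\mathbb E\big[\mathbf 1_{I\ne0}\,|2Q\setminus\mathcal F_I|\big]\le\delta'\ell^d,\qquad\mu(I=0)\,\bar F(X\mid I=0)\le\delta'p\ell^{d-1}.\tag{5.3}$$
Then $(\mathrm P_k)$ holds, provided that $C(\delta'+\varepsilon)\le q$.

Indeed, $\bar F(X)\ge0$ by (F3). By (F2) and averaging, there are $i\ne0$ and a cube $Q'=Q+y$ such that, conditionally on $I=i$,
$$F(X,Q')-Kp\,\mathbb E|\partial'Q'\setminus\mathcal F_i|-\frac p\ell\,\mathbb E|Q'\setminus\mathcal F_i|\ge-C\delta'p\ell^{d-1}-C.$$
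Now apply Proposition 4.3 with the single piece $Q'$.

For $k=k_0$, let $I=0$ if some block in $2Q$ is bad, and let $I$ be the common type otherwise. Step 1 and Proposition 4.2(ii) give (5.3) with $\delta'=o(1)$. So $(\mathrm P_{k_0})$ holds. From now on, we assume $(\mathrm P_{k/2})$.

*Step 3: the cost of contours.* In this step, $X$ is any random packing. Let $A$ be a union of cubes of mesh $\lambda$ in a translate $Q'$ of $Q$. Apply Proposition 4.3 to $X$ on $A$ and to the packing given by $(\mathrm P_{k/2})$ on $Q'\setminus A$. By (F3), for every $i$,
$$F(X,A)\le Kp\,\mathbb E|\partial'A\setminus\mathcal F_i|+Cqp\big(|\partial A|+\ell^{d-1}\big).\tag{5.4}$$

Write $y=L_*j+y'$, where $j\in\{0,\dots,k-1\}^d$ and $y'\in K_0$. Then $Q+y$ is the union of the cubes $K_l+y'$ over $l\in\mathcal K_j=j+\{0,\dots,k-1\}^d$. Let $\mathcal R_j$ consist of the blocks of $\mathcal K_j$ within distance 9 of its complement, and put $n_j=|\Gamma_h\cap\mathcal K_j|$.

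Condition on the pattern formed by $\Gamma_h$ and the colors in $\mathcal K_j$. Split $Q+y$ into the contour region and the $m$ regions of constant color.

Each block of $\Gamma_h\cap\mathcal K_j\setminus\mathcal R_j$ is within distance 4 of a bad block $l$ such that $K_l^+$ lies deep inside the contour region. By the choice of $L_*$, each such bad block contributes at least $c\beta pL_*^{d-1}$ to the left side of Proposition 4.2(ii). So the contour region has
$$F\le pL_*^{d-1}\Big(-c\beta n_j+C\sum_{l\in\mathcal R_j}d_l\Big).$$

To the colored regions we apply (5.4), and we average over $y'$. Each boundary face of such a region touches either $\Gamma_h$ or the boundary of $\mathcal K_j$. A face of the first kind costs at most $C(q+\beta^{d/(d-1)})pL_*^{d-1}$, by (5.2). For small $\beta$ and $q$, this is absorbed by the contour term. A face of the second kind, belonging to block $l$, costs at most $C(q+\mathbb Ed_l)pL_*^{d-1}$.

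Finally, we bound the entropy of the pattern. Each component of $\Gamma_h\cap\mathcal K_j$ meets $\mathcal R_j$ or has at least $h$ blocks. There are at most $C^n$ connected sets of size $n$ through a given block, and at most $m^{1+2dn_j}$ colorings. The Gibbs inequality with weights $e^{-pn_j}$ bounds the entropy by $p\,\mathbb En_j+Ck^{d-1}+k^de^{-ph/2}$. By (F1) and (F2),
$$\bar F(X)\le pL_*^{d-1}\,k^{-d}\sum_j\mathbb E\Big[-c\beta n_j+Cqk^{d-1}+C\sum_{l\in\mathcal R_j}d_l\Big]+k^de^{-ph/2}.\tag{5.5}$$

*Step 4: contours are rare.* Let $X$ have law $\mu$, and put $\pi_h=\mu(0\in\Gamma_h)$. Since $\bar F(X)\ge0$, stationarity and (5.5) give
$$\pi_h\le\frac{C(q+\mathbb Ed_0)}{\beta k}+e^{-ph/2}.\tag{5.6}$$
If block 0 lies in the hull of a contour with diameter in $[h,2h)$, then $\Gamma_h$ meets a fixed ray from 0 within distance $2h$. This has probability at most $(2h+1)\pi_h$.

Let $h_*$ be the power of 2 in $[\sqrt k,2\sqrt k)$. Use $d_0\le C$ in (5.6) and sum over the powers of 2 below $h_*$. We find that block 0 lies in a contour, or in the hull of a contour of diameter less than $h_*$, with probability at most $C/(\beta\sqrt k)+o(1)$.

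From now on, take $h=h_*$. By Step 1, $\mathbb Ed_0\le\varepsilon$ if $k_0$ and $p$ are large. Using (5.6) again,
$$\pi_{h_*}\le\frac{Cq}{\beta k}.$$

*Step 5: closing the induction.* Put $\omega=q^{1-1/(2d)}$. Let $I=0$ if more than $\omega k^{d-1}$ blocks of $2Q$ belong to $\Gamma_{h_*}$. Otherwise, let $I$ be the most frequent color in $2Q$. By Markov's inequality,
$$\mu(I=0)\le\frac{Cq}{\beta\omega}\le\frac12.$$
If $I\ne0$, the discrete isoperimetric inequality shows that at most $C\omega^{d/(d-1)}k^d$ blocks have another color. Hence
$$\mathbb E\big[\mathbf 1_{I\ne0}\,|2Q\setminus\mathcal F_I|\big]\le C\big(\omega^{d/(d-1)}+\varepsilon\big)\ell^d.$$
Applying (5.5) to $X$ conditioned on $I=0$ gives
$$\mu(I=0)\,\bar F(X\mid I=0)\le C\Big(\frac{q^2}{\beta\omega}+\varepsilon\Big)p\ell^{d-1}.$$
So (5.3) holds with
$$\delta'=C\big(q^{1+1/(2d-2)}+\beta^{-1}q^{1+1/(2d)}+\varepsilon\big).$$
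Both exponents of $q$ exceed 1. If $q$ and then $\varepsilon$ are small enough, $(\mathrm P_k)$ follows. None of the choices depends on $k$ or $\mu$, so the induction is complete.

*Step 6: conclusion.* Let $\mu$ be ergodic. The first inequality in (5.3) holds with $\delta'\le q$ for arbitrarily large cubes. By the ergodic theorem, $\mu(0\notin\mathcal F_i)\le q$ for some $i$.

Since $f(\mu)=0$ and $h(X\cap A)\le|A|$, the expected excess per unit volume is $O(p^{-1}\log p)$. By (3.3), with probability at least $1-q-o(1)$, the packing is $(i,\delta)$-crystalline at 0. It remains to take $q<\delta$. The symmetries of $S$ map $\mu$ to ergodic Gibbs measures of all the other types. For small $\delta$ these are distinct, and therefore mutually singular. ∎

### 5.2. Sediment in a vessel

We return to the setting of [BCP]. Let the vessel be the cone $\mathcal D=\{y:y_1>|(y_2,\dots,y_d)|\}$. Let $N$ copies of a suitable body move in $\mathcal D$ as reflecting Brownian motions with drift $(-g,0,\dots,0)$. By Theorem 2.3 and Lemmas 3.2 and 4.1 of [BCP], there is a unique stationary distribution, with density $Z_N^{-1}\exp(-2g\sum_kx_1^k)$.

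Fix $z>0$, and choose $N$ at random with probabilities proportional to $z^NZ_N/N!$. For $y\in\mathcal D$, let $X_{g,y}$ be the resulting packing, seen from a uniformly chosen point of $y/g+[0,g^{-1/2}]^d$.

**Theorem 5.2.** *Let $\delta$ and $z_0$ be as in Theorem 5.1, and suppose that $ze^{-2y_1}\ge z_0$. Let $\mathcal A_\ell$ be the set of packings that, for a single $i$, are $(i,\delta)$-crystalline on more than a fraction $1-\delta$ of $[0,\ell]^d$. Then*
$$\lim_{\ell\to\infty}\liminf_{g\to0}\mathbb P(X_{g,y}\in\mathcal A_\ell)=1.$$

In words, below a certain level the sediment has a common orientation over arbitrarily large distances, although the drift tends to zero and the pressure stays bounded.

*Proof.* The packing is a Poisson process of intensity $ze^{-2gx_1}$, conditioned on the objects being disjoint and contained in $\mathcal D$. As $g\to0$, the intensity seen by $X_{g,y}$ converges locally uniformly to $ze^{-2y_1}$, and the walls recede to infinity. So every weak limit of $X_{g,y}$ is a Gibbs measure with that activity. It is stationary because of the random origin.

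By Theorem 5.1 and the ergodic theorem, $\mathcal A_\ell$ has probability tending to 1 under any such limit. We need this uniformly over the compact set of limits. Choose $z_0$ for $\delta/2$ in Theorem 5.1, as we may. The proof of that theorem gives the required uniformity as follows.

For fixed $p$, (5.6) holds for arbitrarily large $k$, so $\pi_h\le e^{-ph/2}$ for every stationary Gibbs measure. Let $\mathcal M_i$ be the closed convex hull of the ergodic Gibbs measures of type $i$. The bound on $\pi_h$ shows that all contours are finite and each block lies in finitely many hulls. It also shows that the type outside all hulls is approximated, uniformly, by functions of the packing in a bounded region. Gibbs measures have uniformly bounded local densities, so weak convergence gives convergence on all local events. Hence every measure in $\mathcal M_i$ has only ergodic components of type $i$.

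Suppose now that the uniform statement fails. After conditioning on the exterior type, we get $\ell_n\to\infty$, measures $\mu_n\in\mathcal M_i$, and events $B_n$ with $\mu_n(B_n)\ge c>0$, on which at most a fraction $1-\delta$ of $[0,\ell_n]^d$ is $(i,\delta)$-crystalline. Condition on $B_n$ and average over translations by points of this cube. The resulting measures are bounded by $\mu_n/c$. Any limit $\nu$ is stationary and is bounded by $\mu/c$ for some $\mu\in\mathcal M_i$. So $\nu$ is a mixture of ergodic Gibbs measures of type $i$. But under $\nu$, the packing is $(i,\delta)$-crystalline at 0 with probability at most $1-\delta$, which contradicts Theorem 5.1. ∎
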